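\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\hh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title{\bf Symmetries of the Schlesinger equations and algebraic relations between their solutions.}
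\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Schlesinger equations govern isomonodromic deformations of Fuchsian systems. We consider them in any rank and with any number of poles, on the symplectic leaves of dimension at least four with semisimple residues, coprime multiplicities and generic exponents. We prove that generic solutions of any collection of such equations are algebraically independent, unless two of them are related by Schlesinger transformations, middle convolutions, duality and relabelling. This classifies the equations up to algebraic equivalence and gives the full group of birational symmetries of $S_{(n,m)}$. The proof combines the semiclassical limit with reduction modulo $p$.
\end{abstract}

\tableofcontents

\section{Introduction.}

The {\it Schlesinger equations} $S_{(n,m)}$ for $m\times m$ matrices $A_1(u),\dots,A_n(u)$,
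\begin{equation}\label{sch}
\frac{\partial A_i}{\partial u_j}=\frac{[A_i,A_j]}{u_i-u_j}\quad(i\ne j),\qquad
\sum_{j=1}^n\frac{\partial A_i}{\partial u_j}=0,
\end{equation}
keep constant the monodromy of the Fuchsian system
\begin{equation}\label{fuchs}
\frac{d\Phi}{dz}=A(z)\Phi,\qquad A(z)=\sum_{i=1}^n\frac{A_i}{z-u_i}.
\end{equation}
They include the sixth Painlev\'e equation $S_{(3,2)}$ and the Garnier systems $S_{(n,2)}$.

Dubrovin and Mazzocco \cite{DM1,DM2} asked which solutions of one Schlesinger system can be expressed through solutions of another. With this question in view they looked for symmetries, in particular for higher rank analogues of Okamoto's transformations \cite{Ok}, and they computed the symmetries that permute the poles. The other known transformations are the Schlesinger transformations \cite{JM}, duality, and Katz's middle convolution \cite{Katz,DR,HF}. We show that for generic exponents this list is complete, and that it accounts for all algebraic relations between generic solutions.

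Put $N=n+1$, $u_N=\infty$ and $A_N=-A_1-\dots-A_n$. Let $\cU_N$ be the space of $N$ distinct labelled points of $\PP^1$ modulo M\"obius transformations. We take each $A_i$ traceless and semisimple, with distinct eigenvalues $\lambda_{ij}$ of multiplicities $m_{ij}$, where $1\le j\le\ell_i$ and $\ell_i\ge2$. The collection $(m_{ij})$ is the {\it spectral type}. The reduced symplectic leaf $M^*$, consisting of such tuples modulo conjugation, has dimension
$$2g=2+(N-2)m^2-\sum m_{ij}^2 .$$
We call the spectral type {\it basic} if
\begin{equation}\label{basic}
g\ge2,\qquad \gcd(m_{ij})=1,\qquad \sum_{i=1}^N\max_j m_{ij}\le(N-2)m .
\end{equation}
The exponents are {\it generic} over a field $k_0$ if $\lambda$ is a generic point over $k_0$ of the linear space
$$\hh=\Big\{\lambda:\ \sum_jm_{ij}\lambda_{ij}=0\ \text{for all }i\Big\}.$$
The last condition in (\ref{basic}) is only a normalization. Katz's algorithm achieves it by middle convolutions, possibly removing some poles \cite{Katz,Osh}.

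A {\it standard transformation} is a composition of relabellings of poles and eigenvalues, Schlesinger transformations, the duality $A_i\mapsto-A_i^T$, and rank preserving middle convolutions. These are described in Section 2. The last kind exists only when equality holds in the last condition of (\ref{basic}).

To compare different systems we let their poles depend on common times. Let $V$ be a smooth irreducible variety over a countable algebraically closed field $k_0\subset\C$. By a {\it Schlesinger system on} $V$ we mean the pull-back of (\ref{sch}) by a non-constant $k_0$-morphism $V\to\cU_N$, with a basic spectral type and with exponents generic over $k_0$. A local solution $s$ is {\it generic} if its graph is Zariski dense. Equivalently, the field $\C(V)(s)$ generated by the conjugation invariants of the $A_i$ has transcendence degree $2g$ over $\C(V)$. By Proposition \ref{nodiv} and \cite{Bon}, this holds for all initial data outside a countable union of proper subvarieties.

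Our main result is

\begin{thm}\label{main}
Let $s_1,\dots,s_r$ be generic solutions, defined on a common ball, of Schlesinger systems on $V$ of dimensions $2g_1,\dots,2g_r$. Then
$$\trdeg_{\C(V)}\C(V)(s_1,\dots,s_r)=2g_1+\dots+2g_r,$$
unless $s_b$ is obtained from $s_a$ by a standard transformation for some $a\neq b$.
\end{thm}

The systems may coincide, or they may have different ranks and numbers of poles. No independence is required between the exponents of different systems. Standard transformations preserve the spectral type up to relabelling, so different basic types define algebraically independent transcendents. In particular, a generic solution of $S_{(n+1,m)}$ or $S_{(n,m+1)}$ is independent of any number of generic solutions of $S_{(n,m)}$, where $n\ge3$ and $(n,m)\ne(3,2)$.

Consider now the setting of \cite{DM1}, where all $m_{ij}=1$. A {\it symmetry} of $S_{(n,m)}$ is a birational transformation of the space of traceless Fuchsian systems with ordered eigenvalues, taken modulo conjugation, that covers a birational transformation of $\cU_N$ and sends solutions to solutions. It is not assumed to be canonical.

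\begin{thm}\label{group}
Let $n\ge3$, $m\ge2$ and $(n,m)\ne(3,2)$. The group of all symmetries of $S_{(n,m)}$ is
$$\Z^{(n+1)(m-1)}\rtimes\big((\mathfrak S_m\wr\mathfrak S_{n+1})\times\Z/2\big),$$
where the factor $\Z/2$ is omitted for $m=2$. It is generated by the Schlesinger transformations, the permutations of exponents and of poles, and duality.
\end{thm}

Both theorems use a statement about fixed poles. Let $M\supset M^*$ be the {\it phase space}, obtained by allowing connections on non-trivial bundles.

\begin{thm}\label{torelli}
Let $M$ and $M'$ be phase spaces with basic spectral types, arbitrary fixed poles, and exponents generic over $\Q$. Every birational map $M\dashrightarrow M'$ that is an isomorphism outside subsets of codimension at least two is a standard transformation.
\end{thm}

For $g=1$ the description of the symmetries through the geometry of the phase space is due to Okamoto and Sakai \cite{Ok,Sak}. Algebraic relations between Painlev\'e transcendents were studied by Nagloo, Pillay and Freitag \cite{NP,Nag,FN}, and Theorem \ref{main} answers, for generic exponents, the higher dimensional Fuchsian form of the questions posed in \cite{FN}. The classification of phase spaces is part of a programme of Boalch \cite{Boa}. Nakamura and Rains \cite{NR} recovered the spectral curve from the autonomous limits of the four dimensional systems. A Torelli theorem for connections on curves of higher genus is proved in \cite{BM}.

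Let us explain the proof. In characteristic zero $M$ has no non-constant regular functions. Modulo $p$ it is fibred in torsors over Jacobians of spectral curves \cite{BB,Gro,Shen,dCZ}, and every isomorphism must respect this fibration. The Jacobians determine the curves, and the torsors determine the symplectic surface that contains them. Isomorphisms of such surfaces factor into elementary ones, as in \cite{Sak,Ra}. This gives Theorem \ref{torelli}. The idea of obtaining a classical map from a quantum one by reduction modulo large primes comes from work on the Weyl algebra \cite{Tsu,BK}. To pass to the differential equations we use the semiclassical limit considered in \cite{DM1,Tak}. It shows that there are neither invariant divisors nor invariant fibrations.

We make no claim about special exponents, special solutions or irregular singularities.

Section 2 introduces the phase spaces and the standard transformations. Sections 3 and 4 treat spectral curves and reduction modulo $p$. Theorem \ref{torelli} is proved in Section 5. Section 6 deals with the semiclassical limit, and Section 7 contains the proofs of Theorems \ref{main} and \ref{group}. A lemma on Brauer classes is proved in the Appendix.

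\section{Phase spaces and standard transformations.}

\subsection{The phase space.}

The system (\ref{fuchs}) defines the connection $v\mapsto dv+vA\,dz$ on row vectors. Let $M$ be the moduli space of rank $m$ logarithmic connections $(\cE,\nabla)$ on $\PP^1$ whose residue at $u_i$ is semisimple, with eigenspaces $\cE_{ij}$ of dimensions $m_{ij}$ and eigenvalues $\lambda_{ij}$. Then $\deg\cE=0$, and $M^*$ is the open set where $\cE$ is trivial. For generic $\lambda$ the residue theorem shows that all these connections are irreducible.

We use the following facts \cite{IS}. The space $M$ is smooth and quasi-projective of dimension $2g$. It carries a universal connection, since $\gcd(m_{ij})=1$. The Riemann--Hilbert map identifies it analytically with a character variety, which is connected by \cite{HLRV}. When the poles move, (\ref{sch}) extends to an algebraic connection on the family of the spaces $M$. Parallel transport along any path in $\cU_N$ is a biholomorphism between entire fibres. This last fact is the {\it Painlev\'e property}.

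\begin{lm}\label{simply}
The space $M^*$ is non-empty for every $\lambda\in\hh$ with $\lambda_{ij}\ne\lambda_{ij'}$ for $j\neq j'$. For generic $\lambda$ the variety $M$ is unirational and simply connected.
\end{lm}

\begin{proof}
Order each partition decreasingly. An $N$-tuple of flags in $\C^m$ with graded pieces of dimensions $m_{ij}$ is a representation of a star-shaped quiver. By (\ref{basic}) its dimension vector is indivisible, non-isotropic, and lies in the fundamental region. Hence it is a Schur root \cite{Kac}. For a suitable generic stability condition the stable tuples therefore have a non-empty smooth projective moduli space $\mathcal N$ \cite{Scho,King}. It is unirational, and so simply connected.

The matrices that preserve the $i$-th flag and act on its graded pieces by the scalars $\lambda_{ij}$ form a coset of the nilradical $\mathfrak n_i$ of its stabilizer. A stable tuple has only scalar endomorphisms, so $\sum\mathfrak n_i=\mathfrak{sl}_m$. The equation $\sum A_i=0$ thus defines a bundle of affine spaces over $\mathcal N$, which is an open subset of $M^*$. The lemma follows because $M$ is smooth and connected.
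\end{proof}

\subsection{Standard transformations.}

A {\it scalar shift} replaces $A_i$ by $A_i+c_i$, where $\sum c_i=0$. Each operation below is followed by the shift that restores tracelessness.

1. {\it Relabelling} permutes the poles and the eigenvalues at each pole. It is followed by the M\"obius transformation that restores $u_1=0$, $u_2=1$, $u_N=\infty$.

2. {\it Duality} replaces a connection by its dual.

3. {\it Schlesinger transformations.} Passing to the kernel of the projection $\cE\to\cE_{ij}$ raises $\lambda_{ij}$ by one. These modifications commute and are invertible. They give isomorphisms $T_\nu$ that raise $\lambda$ by $\nu$, for $\nu$ in the lattice
$$\Lambda=\Big\{(\nu_{ij})\ \text{integral}:\ \sum m_{ij}\nu_{ij}=0\Big\}.$$
The sublattice $\Lambda_0$ where $\nu_{ij}$ is independent of $j$ acts trivially.

4. {\it Rank preserving middle convolution.} Suppose that $\sum_im_{i1}=(N-2)m$. Shift so that $\lambda_{i1}=0$ for $i<N$, and let $\kappa$ be the resulting value of $\lambda_{N1}$. Factoring each $A_i$ through its image, write
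$$A(z)=\mathsf P(z-\mathsf U)^{-1}\mathsf Q,\qquad \mathsf R=\mathsf Q\mathsf P,$$
where $\mathsf U$ acts by $u_i$ on the $i$-th summand of $\bigoplus_{i<N}\operatorname{im}A_i$. The matrix $\mathsf R+\kappa$ has rank $m$. Factor it as $\tilde{\mathsf Q}\tilde{\mathsf P}$ through $\C^m$, and put $\tilde A(z)=\tilde{\mathsf P}(z-\mathsf U)^{-1}\tilde{\mathsf Q}$. This operation preserves the spectral type and the Schlesinger equations, and acts on $\hh$ by a reflection \cite{DR,HF}. It corresponds to an isomorphism of character varieties \cite{Katz,DR}. Being both birational and biholomorphic, it is an isomorphism of phase spaces.

Define line bundles on $M$ by
$$\Theta=\det R\Gamma(\cE(-1))^{-1},\qquad \cL_\nu=\bigotimes(\det\cE_{ij})^{\nu_{ij}}\quad(\nu\in\Lambda/\Lambda_0).$$
The bundle $\Theta$ is trivial on $M^*$. The exact sequences of the modifications give
\begin{equation}\label{pull}
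T_\nu^*\Theta=\Theta\otimes\cL_\nu,\qquad T_\nu^*\cL_{\nu'}=\cL_{\nu'} .
\end{equation}

\section{Spectral curves.}

Let $k$ be an algebraically closed field, $u\in\cU_N(k)$ and $\mu\in\hh(k)$. Write the points of the total space of $\Omega^1_{\PP^1}(u_1+\dots+u_N)$ as $y\,dx$, and compactify it by a section $\sigma$ at infinity. In the fibre over $u_i$ blow up the points with residues $\mu_{ij}$. Call the resulting surface $S=S(u,\mu)$.

Let $E_{ij}$ be the exceptional curves and $F$ the class of a fibre. Let $F_i=F-\sum_jE_{ij}$ be the proper transform of the fibre over $u_i$, and put $\Sigma=\sigma+(N-2)F$. Then $\sigma^2=2-N$ and $F_i^2=-\ell_i$. The form $\omega=dy\wedge dx$ has divisor $-Y$, where $Y=2\sigma+\sum F_i$. Put $S^\circ=S\setminus Y$. Near $E_{ij}\cap S^\circ$ the functions $x$ and $y-\mu_{ij}/(x-u_i)$ are coordinates.

The classes orthogonal to all components of $Y$ form the lattice
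$$Q=\Big\{\gamma=r\Sigma-\sum r_{ij}E_{ij}:\ \sum_jr_{ij}=r\ \text{for all }i\Big\}.$$
Put $\mu(\gamma)=\sum r_{ij}\mu_{ij}$. The class $\gamma$ of a complete curve in $S^\circ$ lies in $Q$ and has $r_{ij}\ge0$. It also has $\mu(\gamma)=0$, by the residue theorem for the trace of $y\,dx$. The class
$$C=m\Sigma-\sum m_{ij}E_{ij}$$
is primitive, and $C^2=2g-2$. The linear form $\mu(\gamma)$ vanishes identically on $\hh_\Q$ only for $\gamma\in\Z C$.

In this section we assume that the characteristic is zero or large in terms of $(m_{ij})$. We also assume that $\mu(\gamma)\ne0$ for the following elements of $Q$:
\begin{itemize}
\item the differences $E_{ij}-E_{ij'}$ with $j\neq j'$;
\item the classes $\gamma\ne0,C$ with $0\le r_{ij}\le m_{ij}$;
\item the classes with $\gamma^2=-2$ and $\gamma\cdot C=0$.
\end{itemize}
By the Hodge index theorem this list is finite, so the assumption holds for generic $\mu$.

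\begin{lm}\label{curves}
(a) The curves $C_b\in|C|$ disjoint from $Y$ are integral. They form an affine space $B$ of dimension $g$, modelled on $H^0(S,C+K_S)\cong H^0(C_b,K_{C_b})$. They have no base points, and the general one is smooth.

(b) The only irreducible curves orthogonal to $C$ are the components of $Y$.
\end{lm}

\begin{proof}
(a) Integrality follows from the assumption on $\mu$. In characteristic zero, Lemma \ref{simply} gives a matrix $A(z)$ with exponents $\mu$. Near $u_i$ the matrix $(z-u_i)A(z)$ splits into blocks $\mu_{ij}+O(z-u_i)$. So the closure $C_0$ of $\det(y-A(x))=0$ lies in $S^\circ$ and has class $C$.

The surface $S$ is rational and $K_S$ is trivial on $C_0$. Hence restriction gives $H^0(C+K_S)\cong H^0(K_{C_0})$ and an exact sequence
$$0\to k\to H^0(S,C)\to H^0(C_0,K_{C_0})\to0.$$
Therefore the curves in question are given by the sections $s_0+s_Yt$ with $t\in H^0(C+K_S)$, where $s_0$ and $s_Y$ define $C_0$ and $Y$. The dualizing sheaf of an integral Gorenstein curve of positive genus is generated by its sections. So there are no base points, and Bertini's theorem applies. The existence of a smooth member is a constructible condition on $(u,\mu)$, so it persists in large characteristic. The remaining arguments hold in any characteristic.

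(b) Let $E=aF+r\Sigma-\sum r_{ij}E_{ij}$ be an irreducible curve other than $\sigma$, $F_i$, $E_{ij}$. Then $a=E\cdot\sigma$, $r$, $r_{ij}$ and $E\cdot F_i=r-\sum_jr_{ij}$ are non-negative, and
\begin{equation}\label{nef}
E\cdot C\ge am+\sum_i(E\cdot F_i)\max_jm_{ij}+r\Big((N-2)m-\sum_i\max_jm_{ij}\Big).
\end{equation}
If $E\cdot C=0$, then $E$ is disjoint from $Y$, so $\mu(E)=0$. The Hodge index theorem and adjunction give $E^2=-2$. This has been excluded.
\end{proof}

Let $\mathcal C\subset B\times S^\circ$ be the universal curve, $C_\eta$ its generic fibre over $B$, and $J$ the Jacobian of $C_\eta$. Part (b) of the next lemma is of a known kind; compare \cite{CG,NR}.

\begin{lm}\label{jac}
(a) The group $\Pic C_\eta$ is generated by the $E_{ij}$. The map $\nu\mapsto t_\nu=\cO(-\sum\nu_{ij}E_{ij})$ is an isomorphism $\Lambda/\Lambda_0\to J(k(B))$.

(b) $\End_{k(B)}J=\Z$.

(c) For $k=\C$ the monodromy of the family of smooth curves acts irreducibly on $H^1(C_b,\C)$.
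\end{lm}

\begin{proof}
(a) The variety $\mathcal C$ is a bundle of affine spaces over the complement in $S^\circ$ of the base locus of $|C+K_S|$. This base locus is disjoint from the curves $C_b$, so its part in $S^\circ$ is finite by Lemma \ref{curves}(b). All fibres of $\mathcal C\to B$ are integral. Hence
$$\Pic C_\eta=\Pic\mathcal C=\Pic S^\circ=\Big(\bigoplus\Z E_{ij}\Big)/\Lambda_0 .$$
Since $\deg E_{ij}=m_{ij}$, there is a divisor of degree one. Thus $J(k(B))=\Pic^0C_\eta$.

(b) Let $W\subset\mathcal C\times_B\mathcal C$ consist of the pairs of points that impose independent conditions on $H^0(C+K_S)$. It is a bundle of affine spaces over an open subset of $S\times S$, so $\Pic W$ is generated by classes from the two factors. Its generic fibre over $B$ is $C_\eta\times C_\eta$ minus the diagonal and the graph of the hyperelliptic involution, if there is one. So every correspondence on $C_\eta$ acts on $J$ as an integer. A multiple of any endomorphism comes from a correspondence, and (b) follows.

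(c) The variety $W$ is rational. By the theorem of the fixed part \cite{Del}, every monodromy invariant class in $H^1(C_b,\Q)^{\otimes2}$ is therefore a Hodge class. By (b), the commutant of the monodromy consists of scalars. The monodromy is semisimple \cite{Del}, so it is irreducible.
\end{proof}

\section{Reduction modulo $p$.}

Let $\lambda$ be generic over $\Q$. Choose a finitely generated ring $R\subset\C$ over which $u$, $\lambda$, $M$ and any given finite set of further objects are defined. For a large prime $p$ choose a minimal prime of $R$ over $p$, and let $k$ be the algebraic closure of its residue field. By generic flatness, $\lambda$ remains generic over $\mathbb F_p$. An identity that holds for infinitely many $p$ holds over $\C$. The word {\it bounded} will mean bounded independently of $p$.

The reduction $M_k$ is the moduli space of connections over $k$. Indeed, these connections are irreducible by the residue theorem. So consecutive degrees in a splitting of $\cE$ differ by at most $N-2$. The stack of connections satisfying this bound is of finite type over $R$, and its description by $M$ spreads out.

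\subsection{The spectral curve of the $p$-curvature.}

The Weyl algebra $k\langle z,\partial_z\rangle$ is an Azumaya algebra of degree $p$ over its centre $k[x,y]$, where $x=z^p$ and $y=\partial_z^p$. Put
$$\mu=\lambda^p-\lambda,\qquad S=S(u^p,\mu).$$
Then $\mu$ is generic and Section 3 applies. The next proposition adapts the construction of \cite{BB,Gro}.

\begin{prop}\label{hitchin}
The Weyl algebra over $k(x,y)$ extends to an Azumaya algebra $\cA$ on $S^\circ$, and there is a morphism $h:M_k\to B$ with the following properties.

(a) All fibres of $h$ are non-empty and irreducible of dimension $g$.

(b) The generic fibre $M_\eta$ is the $J$-torsor of splitting modules of $\cA|_{C_\eta}$ of a certain degree. In particular $\cO(M_k)=k[B]$.

(c) The maps $T_\nu$ commute with $h$ and with the action of $J$, and $T_{p\nu}$ is the translation by $t_\nu$.

(d) On $M_\eta$ the bundle $\Theta$ is numerically $p$ times the principal polarization.
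\end{prop}

\begin{proof}
Put $\partial_{ij}=\partial_z-\lambda_{ij}/(z-u_i)$; at infinity use the coordinate $1/z$. Jacobson's formula gives
\begin{equation}\label{jacobson}
\partial_{ij}^{\,p}=y-\mu_{ij}/(x-u_i^p).
\end{equation}
So $z$ and $\partial_{ij}$ generate a Weyl algebra whose centre is generated by the coordinates of $S^\circ$ near $E_{ij}$. These algebras glue to $\cA$.

Take a connection, or a family of connections. Put $\delta=(z-u_i)\partial_z$. Then $(x-u_i^p)y=\delta^p-\delta$ is a horizontal endomorphism of $\cE$ near $u_i$, and it acts on $\cE_{ij}$ by $\mu_{ij}$. In this way $\cE$ becomes a sheaf on the total space of $\Omega^1(\sum u_i^p)$. Its localization at the point $(u_i^p,\mu_{ij})$ has the scalar residue $\lambda_{ij}$, so it is preserved by $\partial_{ij}$. We obtain an $\cA$-module $\cV$ on $S^\circ$.

The characteristic polynomial of $y$ on $\cE$ is horizontal, so its coefficients lie in $k(x)$. By (\ref{jacobson}) it defines a curve $C_b\in B$, and we put $h(\cE,\nabla)=b$. The sheaf $\cV$ is torsion free of rank $p$ on $C_b$. Conversely, the direct image of such an $\cA$-module is a connection with the prescribed residues. Its degree is divisible by $p$, by the residue theorem.

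The Brauer group of a curve over an algebraically closed field vanishes. Hence $\cV=\cV_0\otimes\cF$, where $\cV_0$ is a fixed splitting module on $C_b$ and $\cF$ is torsion free of rank one. The condition $\deg\cE=0$ selects exactly one degree for $\cF$. Compactified Jacobians of integral locally planar curves are irreducible \cite{AIK}, which proves (a). For smooth curves we get the torsor in (b). A regular function on $M_k$ then lies in $k(B)$, and it lies in $k[B]$ because $h$ is surjective.

The modifications are local near the $E_{ij}$ and commute with tensoring by line bundles on $C_b$. The $p$-th power of a modification multiplies $\cV$ near $E_{ij}$ by $x-u_i^p$. This gives (c).

For (d), normalize the Poincar\'e bundle at a point. Then the determinant of the fibre of $\cE$ at a general $z$ is numerically trivial. So $\Theta$ is numerically $\det R\Gamma(\cV_0\otimes\cF)^{-1}$. Now filter $\cV_0$ by $p$ line bundles.
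\end{proof}

\begin{lm}\label{classical}
A standard transformation $w:M\to\tilde M$ acts on spectral curves through a birational map $w_0:S\dashrightarrow\tilde S$ with $w_0^*\tilde\omega=\pm\omega$. For duality $w_0$ is $y\mapsto-y$. For a scalar shift it is $y\mapsto y+\sum_{i<N}(c_i^p-c_i)/(x-u_i^p)$. For middle convolution it is, up to these shifts,
\begin{equation}\label{mc}
(x,y)\mapsto\big(x+(\kappa^p-\kappa)/y,\ y\big).
\end{equation}
\end{lm}

\begin{proof}
Only the last case needs an argument. Away from the poles $\cE$ is the cokernel of $\partial_z-A$. So its spectral curve is the zero set of the reduced norm of this matrix over the skew field of fractions of the Weyl algebra. Schur complements give
$$\Nrd(\partial_z-A)\,\Nrd(z-\mathsf U)=y^m\,\Nrd(z-\mathsf U-\mathsf R\,\partial_z^{-1}).$$
The automorphism $z\mapsto z-\kappa\partial_z^{-1}$, $\partial_z\mapsto\partial_z$ replaces $\mathsf R$ by $\mathsf R+\kappa$ in the last factor. By Jacobson's formula it acts on the centre by $x\mapsto x-(\kappa^p-\kappa)/y$, $y\mapsto y$.
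\end{proof}

\subsection{Functions and line bundles.}

Fix over $R$ an embedding of $M$ in a projective space. A rational function has {\it degree at most} $e$ if it is a ratio of two forms of degree $e$. The $p$-curvature is a polynomial of degree at most $p$ in the entries of the $A_i$. Hence the affine coordinates of $h$ have degree $O(p)$.

\begin{lm}\label{degree}
There is a constant $c$, independent of $p$, with the following property. If $P\in k[B]$, $dP\ne0$, and $P\circ h$ has degree at most $e$, then $\deg P\le ce/p$.
\end{lm}

\begin{proof}
For some fixed $a$ the bundle $\cO(a)\otimes\Theta^{-1}$ is generated by its sections. By Proposition \ref{hitchin}(d), the general fibre of $h$ then has degree at least $(p/a)^g$. A general line in $B$ meets a general level set of $P$ in $\deg P$ distinct general points. The fibres over these points are components of the intersection of the closure of $M_k$ with $g-1$ hypersurfaces of degree $O(p)$ and one of degree $e$. B\'ezout's inequality gives $(p/a)^g\deg P=O(p^{g-1}e)$.
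\end{proof}

\begin{cor}\label{picard}
We have $\cO(M)=\C$. For large $p$,
$$\Pic(M)_\Q=\Pic(M_k)_\Q=\Q\Theta\oplus(\Lambda/\Lambda_0)_\Q,$$
where $\nu$ stands for $\cL_\nu$.
\end{cor}

\begin{proof}
A non-constant regular function would reduce to some $P\circ h$ of bounded degree with $dP\neq0$. This contradicts Lemma \ref{degree}.

By Proposition \ref{hitchin}(a), every prime divisor of $M_k$ that does not dominate $B$ has a principal multiple. So $\Pic(M_k)_\Q=\Pic(M_\eta)_\Q$. By Lemma \ref{jac}(b), this group modulo algebraically trivial classes is spanned by the ample class $\Theta$. The algebraically trivial classes embed in $J^\vee(k(B))_\Q$. By (\ref{pull}) and Proposition \ref{hitchin}(c), $\cL_{p\nu}$ is the image of $t_\nu$ under the isogeny $J\to J^\vee$ defined by $\Theta$. Lemma \ref{jac}(a) now gives the formula for $M_k$.

It remains to show that reduction is injective. Let $\overline M$ be a smooth projective compactification of $M$. It is unirational, so $\Pic\overline M$ is finitely generated and is detected modulo torsion by finitely many curves. A class that becomes trivial on $M_k$ has the same degrees on these curves as some combination of boundary divisors. Hence it is torsion on $M$.
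\end{proof}

\section{Isomorphisms of phase spaces.}

In this section we prove Theorem \ref{torelli}. Let $f:M\dashrightarrow M'$ be an isomorphism in codimension one. We reduce it modulo a large prime $p$. Primes mark the objects attached to $M'$.

\subsection{Reconstruction of the surface.}

\begin{lm}\label{surface}
There is a birational map $\phi:S\dashrightarrow S'$ with $\phi^*\omega'=\pm\omega$ that takes the spectral curve of a general point of $M_k$ to the spectral curve of its image under $f$.
\end{lm}

\begin{proof}
The map $f$ identifies the rings of regular functions. So it induces an isomorphism $\beta:B\to B'$ with $h'f=\beta h$. The coordinates of $h'f$ have degree $O(p)$, so $\beta$ has bounded degree by Lemma \ref{degree}.

A birational map between torsors under abelian varieties is an isomorphism. Hence $M_\eta\cong M'_\eta$ and $J\cong J'$. By Lemma \ref{jac}(b) the latter isomorphism respects the principal polarizations. The Torelli theorem over an arbitrary field \cite{Ser} shows that it equals $e\phi_*$ for an isomorphism $\phi:C_\eta\to C'_\eta$ and a sign $e$.

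{\it The Brauer classes correspond.} An Azumaya algebra on $C_\eta$ that splits over the separable closure of $k(B)$ has a class in $H^1(k(B),\mathbf{Pic}_{C_\eta})$. This class is represented by the torsor of splitting modules. By the Hochschild--Serre sequence it determines the Brauer class modulo $\Br k(B)$. Therefore
$$\phi^*[\cA']-e[\cA]=\alpha\quad\text{for some }\alpha\in\Br k(B).$$
Consider the pairing $\Pic C_\eta\times\Br C_\eta\to\Br k(B)$, given by restriction to closed points followed by corestriction \cite[\S6.4]{CTS}. The algebra $\cA$ splits on the affine lines $E_{ij}\cap S^\circ$. By Lemma \ref{jac}(a) it pairs trivially with all of $\Pic C_\eta$. The same is true of $\cA'$. Pairing with a divisor of degree one gives $\alpha=0$.

{\it The map $\phi$ has bounded degree.} The equation of $C_b$ is linear in $b$. So $k(\mathcal C)=k(x,y,b_1,\dots,b_{g-1})$ for suitable affine coordinates on $B$. The data $(u^p,\mu,u'^p,\mu',\beta)$ range over a fixed scheme of finite type over $\Z$. Over the locus of smooth curves, the scheme of isomorphisms $C_b\to C'_{\beta(b)}$ is finite, because $g\ge2$. The map $\phi$ is given by an irreducible component of this scheme. The components of the geometric fibres of a morphism of finite type form a bounded family. Hence $\phi^*x'$ and $\phi^*y'$ are rational functions of $x,y,b_1,\dots,b_{g-1}$ of bounded degree.

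{\it The map $\phi$ descends to $S$.} In the notation of the Appendix, $[\cA]=[y\,dx]$. So the form $\phi^*(y'dx')-e\,y\,dx$ has bounded degree and trivial Brauer class. By Lemma \ref{cartier} it is closed, that is, $\phi^*\omega'=e\omega$ on $\mathcal C$. It follows that $\phi^*x'$ and $\phi^*y'$ are killed by all $\partial/\partial b_l$. Their degrees are less than $p$, so they lie in $k(x,y)$. The same argument applies to $\phi^{-1}$.
\end{proof}

\subsection{Factorization.}

\begin{lm}\label{factor}
Let $\phi:S\dashrightarrow S'$ be a birational map with $\phi^*\omega'=\pm\omega$ that takes a general curve of $B$ to a general curve of $B'$. Then $\phi=w_0$, where $w$ is composed of relabellings, duality and at most $m^2$ middle convolutions.
\end{lm}

\begin{proof}
We first show that $\phi$ is an isomorphism. Let $\pi:W\to S$ be a minimal sequence of blow-ups such that $\pi'=\phi\pi$ is a morphism. The general curves avoid the points of indeterminacy, so $\pi^*C\sim\pi'^*C'$. Suppose that $\pi$ is not an isomorphism, and let $E$ be its last exceptional curve. Then $\pi'(E)$ is a curve orthogonal to $C'$ with self-intersection at least $-1$. By Lemma \ref{curves}(b), $N'=3$, $\pi'(E)=\sigma'$, and $\pi'$ is an isomorphism near $E$. So $E$ meets three other curves orthogonal to $\pi^*C$. These curves are $\pi$-exceptional or lie over $Y$. But the support of $Y$ has normal crossings, so $E$ meets at most two of them. Thus $\phi$ is a morphism, and by symmetry an isomorphism.

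It maps $Y$ to $Y'$, and so $\sigma$ to $\sigma'$. The nef class $G=\phi^*F'$ therefore has the form
$$G=F+\gamma,\qquad\gamma=r\Sigma-\sum r_{ij}E_{ij}\in Q,\qquad r=G\cdot F,\quad r_{ij}\ge0 .$$
By (\ref{basic}), every element of $Q$ with $r_{ij}\ge0$ meets $C$ non-negatively. Hence $m'=m+\gamma\cdot C\ge m$. By symmetry $m'=m$ and $\gamma\cdot C=0$. The Hodge index inequality for $F+G$ and $C$ gives $r\le m^2$.

Suppose that $r>0$. Relabel so that $r_{i1}=\max_jr_{ij}$, and put $\rho=\Sigma-\sum_iE_{i1}$. Both $\rho$ and $\gamma-\rho$ meet $C$ non-negatively, so $\rho\cdot C=0$. This is the condition under which the rank preserving middle convolution $w$ is defined. By the first paragraph, $w_0:S\to\tilde S$ is an isomorphism. By (\ref{mc}), a general fibre of the new ruling is the graph of a 1-form with residues $\mu_{i1}$ and one further simple pole. So its class is $F+\rho$. From $G^2=0$ we get
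$$(N-2)r^2+2r=\sum r_{ij}^2\le r\sum_ir_{i1}.$$
Consequently
$$G\cdot(F+\rho)=r+1+(N-2)r-\sum_ir_{i1}\le r-1 .$$
Replacing $\phi$ by $\phi w_0^{-1}$ thus lowers $r$. After at most $m^2$ steps $r=0$ and $G=F$.

Then $\phi$ covers a M\"obius transformation that matches the poles. After a relabelling it has the form $(x,y)\mapsto(x,\pm y+a(x))$. The trace of $y$ over the $x$-line vanishes on all curves of $B$ and of $B'$. Hence $a=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{torelli}]
Only finitely many transformations $w$ can occur in Lemma \ref{factor}. We include all of them in the choice of $R$. One of them occurs for infinitely many $p$, and we replace $f$ by $fw^{-1}$. Now the spectral types and the poles of $M$ and $M'$ coincide, and for infinitely many $p$ we have $\mu'=\mu$ and $h'f=h$.

Fix such a $p$. The map $f$ induces $\pm1$ on $J$. The sign $-1$ would give $2[\cA]=0$, as in the proof of Lemma \ref{surface}. This is impossible, since the skew field of the Weyl algebra has order $p$ in the Brauer group. So $f$ commutes with the action of $J$.

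Since $\mu'=\mu$, the vector $\lambda'-\lambda$ has entries in $\mathbb F_p$. It lifts to some $\nu'\in\Lambda$, because $\gcd(m_{ij})=1$. Then $T_{\nu'}^{-1}f$ is the translation by a point of $J(k(B))$. By Lemma \ref{jac}(a) and Proposition \ref{hitchin}(c) it equals some $T_{p\nu''}$. Hence $f$ reduces to $T_{\nu(p)}$ for some $\nu(p)\in\Lambda$.

By (\ref{pull}), the fixed bundle $f^*\Theta'\otimes\Theta^{-1}$ reduces to $\cL_{\nu(p)}$. By Corollary \ref{picard}, the class $\nu$ of $\nu(p)$ in the torsion free group $\Lambda/\Lambda_0$ does not depend on $p$. So $f=T_\nu$ modulo infinitely many primes, and therefore over $\C$.
\end{proof}

\section{The semiclassical limit.}

Consider a Schlesinger system on $V$. After shrinking $V$, choose a vector field $\partial$ on $V$, defined over $k_0$, with $\partial u\ne0$. Let $K$ be the algebraic closure of $\C(V)$. We regard $M$ as a variety over $K$; the preceding results apply by the Lefschetz principle. The equations extend $\partial$ to a regular derivation $D$ on $M$, and on products of such spaces. {\it Invariant} will mean stable under $D$. On $M^*$ we have
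$$D=\partial+X,\qquad X=\sum_i(\partial u_i)X_i,\qquad X_iA(z)=\Big[A(z),\frac{A_i}{z-u_i}\Big],$$
where $\partial$ acts with the matrices $A_i$ fixed.

\subsection{The isospectral flow.}

Let $k_1$ be the algebraic closure of $k_0(V,\lambda)$. We now apply Section 3 over $k_1$ with $\mu=\lambda$. For analytic arguments we embed $k_1$ in $\C$ by evaluation at a generic point of $V$.

Let $\chi:M^*\to B$ send $A$ to the curve $\det(y-A(x))=0$. We recall the standard description of this map \cite{AHH,Bea}. Its fibre over a smooth curve is $\Pic^{g-1}(C_b)$ minus the theta divisor $\vartheta$. A line bundle $\cL$ corresponds to multiplication by $y$ on $x_*\cL\cong\cO(-1)^m$. The field $X_i$ is tangent to the fibres and is translation invariant. Up to a sign independent of $i$, it is given by the functional
\begin{equation}\label{linear}
\xi\mapsto\sum_{x(q)=u_i}\Res_q(y\xi),\qquad\xi\in H^0(C_b,K_{C_b}).
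\end{equation}

\begin{lm}\label{dense}
For every $r$, the flow of $X$ is Zariski dense in the generic fibre of $\chi^r:(M^*)^r\to B^r$.
\end{lm}

\begin{proof}
We first show that $X\ne0$. Here $N\ge4$. The $X_i$ have the Hamiltonians $H_i=\frac12\Res_{u_i}\tr A(z)^2$, so it suffices to show that $H_3,\dots,H_{N-1}$ are independent on $B$. The variation of $\tr A^2$ along $B$ is given by the restriction map
$$H^0(S,C+K_S)\to H^0(\sigma,\cO(N-4)).$$
The class $C+K_S$ is effective. A curve meeting it negatively would be a $(-1)$-curve orthogonal to $C$, and there is none by Lemma \ref{curves}(b). So $C-\frac12Y=\frac12C+\frac12(C+K_S)$ is nef and big. Its round-up is $C-\sigma$. The Kawamata--Viehweg theorem gives $H^1(C+K_S-\sigma)=0$, so the restriction map is surjective.

The Zariski closure of the flow is a translate of an abelian subvariety of $J_1\times\dots\times J_r$, defined over $k_1(B^r)$, whose projection to each factor is non-zero. The factors are simple by Lemma \ref{jac}(b). They are pairwise non-isogenous, since otherwise $J$ would have a constant part, contrary to Lemma \ref{jac}(a). So this subvariety is the whole product.
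\end{proof}

Choose locally on $B$ a symplectic basis of cycles. Let $\xi_k$ be the normalized differentials, $\tau$ the period matrix, and $\theta(w)$ the theta function whose divisor is $\vartheta$. The tangent space $T_bB$ is identified with $H^0(K_{C_b})$ by $\dot b\mapsto\dot y\,dx$. So the $a$-periods $a_k$ of $y\,dx$ are local coordinates on $B$. The matrix $\tau$ is the Jacobian matrix of the $b$-periods, and hence
\begin{equation}\label{cubic}
\partial\tau_{kl}/\partial a_j\ \text{ is symmetric in } j,k,l .
\end{equation}
The identity for eigenprojectors used in the next proof is known; see for instance \cite{Du}.

\begin{lm}\label{drift}
Let $P\in k_1(B)$. Then, for a locally defined function $c$ on $B$,
$$\partial(P\circ\chi)=\pm X\Big(\sum_k\frac{\partial P}{\partial a_k}\,\frac{\partial\log\theta}{\partial w_k}\Big)+c .$$
\end{lm}

\begin{proof}
Let $\Pi(q)$ be the eigenprojector of $A(x)$ at $q\in C_b$, and put
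$$\Omega(q,q')=\tr\big(\Pi(q)\Pi(q')\big)\frac{dx\,dx'}{(x-x')^2}.$$
Differentiating an eigenvalue with the residues fixed, we find
$$\frac{\partial y}{\partial u_i}\,dx=\frac{\tr(\Pi A_i)}{(x-u_i)^2}\,dx=\sum_{x(q')=u_i}\Res_{q'}\,y(q')\,\Omega(q,q').$$
We have $\Pi\,dx=\psi\psi^*$, where $\psi$ and $\psi^*$ are dual bases of $H^0(\cL(F))$ and $H^0(K_{C_b}\otimes\cL^{-1}(F))$. The expression $\psi^*(q)\psi(q')/(x-x')$ has its only pole on the diagonal, so it is the Szeg\H o kernel of $\cL$. Thus $\Omega$ is a product of two Szeg\H o kernels. By \cite[Cor.~2.12]{Fay},
$$\Omega=\Omega_0+\sum_{k,l}\frac{\partial^2\log\theta}{\partial w_k\partial w_l}\,\xi_k(q)\,\xi_l(q'),$$
where $\Omega_0$ does not depend on $\cL$. The lemma now follows from (\ref{linear}).
\end{proof}

\subsection{Invariant divisors and fibrations.}

An invariant divisor or subfield over $K$ involves finitely many complex constants. Specializing them to general values in the algebraic closure of $k_0(\lambda)$, we may assume that it is defined over $k_1$.

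Since $\lambda$ is generic over $k_0(V)$, we can then make the substitution
\begin{equation}\label{scale}
\lambda\mapsto\lambda/\epsilon,\qquad A_i\mapsto A_i/\epsilon .
\end{equation}
It produces an object on the same variety $M^*$, defined over $k_2=k_1((\epsilon^{1/e}))$ for some $e$, and invariant under $\epsilon\partial+X$. The bundles $\cL_\nu$ are unchanged.

\begin{prop}\label{nodiv}
No power $M^r$ contains an invariant divisor. In particular $M^r$ has no rational first integral outside $K$.
\end{prop}

\begin{proof}
Let $Z$ be a non-zero effective invariant divisor. Since $M$ is unirational, $\Pic M^r=(\Pic M)^r$. By Corollary \ref{picard} the class of $Z$ has components $d_a\Theta+\cL_{\nu_a}$ in $\Pic(M)_\Q$. They are not all zero, because $M^r$ has only constant regular functions. After a Schlesinger transformation we may assume, by (\ref{pull}), that some $\nu_a\ne0$.

Apply (\ref{scale}), and let $Z_0\subset(M^*)^r$ be the limit at $\epsilon=0$, possibly empty. It is invariant under $X$, and its class has components $\cL_{\nu_a}$. By Lemma \ref{dense} it misses the generic fibre of $\chi^r$. So $\cL_{\nu_a}$ is torsion on $\Pic^{g-1}(C_\eta)\setminus\vartheta$.

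The computation that gave (\ref{pull}) shows that $\cL_\nu$ is there the restriction of $t_\nu^*\vartheta-\vartheta$. For $\nu\ne0$ this class is numerically trivial, and it is not torsion by Lemma \ref{jac}(a). The kernel of restriction is $\Z\vartheta$, so we have a contradiction.

The last claim follows because the polar divisor of a first integral is invariant.
\end{proof}

\begin{prop}\label{nofib}
Every invariant field $K\subset L\subset K(M)$ has transcendence degree $0$ or $2g$ over $K$.
\end{prop}

\begin{proof}
Apply (\ref{scale}) to get a field $k_2\subset\tilde L\subset k_2(M^*)$. Let $L_0\subset k_1(M^*)$ be the field of values at $\epsilon=0$ of those elements that are finite there. It is stable under $X$. Transcendence degree does not increase on passing to residue fields. Applying this to both steps of the tower, we get $\trdeg_{k_1}L_0=\trdeg_KL$.

{\it Step 1: the leading order.} Let $\cF$ be the foliation defined by $L_0$ on the family of tori $\Pic^{g-1}(C_b)$. It is invariant under $X$. By Lemma \ref{dense} we can shrink $B$ so that $\cF$ is a subbundle whose vertical part has constant rank. By the same lemma, the vertical part of $\cF$ and its projection to $TB$ are constant along each torus. The vertical part has algebraic leaves, so it is the Lie algebra of an abelian subvariety of $J$. There are therefore two cases:
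\begin{itemize}
\item[(i)] $\cF$ contains the tori, that is, $L_0\subset k_1(B)$;
\item[(ii)] $\cF$ is a horizontal lift of a subbundle $\cG\subset TB$.
\end{itemize}

We record three facts about case (ii). First, the horizontal flows identify the tori, so $\tau$ is constant along $\cG$. Second, the kernel of $X$ is $k_1(B)$, so $k_1(B)$ and $L_0$ are linearly disjoint over their intersection. Hence the functions in $L_0\cap k_1(B)$ cut out $\cG$. Third, an element of $L_0$ with an $X$-primitive in $k_1(M^*)$ has one in $L_0$. To see this, choose a transcendence basis $(b_l)$ of $k_1(M^*)$ over $L_0$ inside $k_1(B)$. Take the normalized trace of the primitive to $L_0(b_l)$, and specialize the $b_l$ to rational numbers.

We shall also use the following observation on a generic torus.
\begin{itemize}
\item[$(*)$] Let $\zeta(w)$ be meromorphic and $\Z^g$-periodic, and suppose that it changes by constants under $\tau\Z^g$. If $X\zeta$ is constant, then $\zeta$ is constant.
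\end{itemize}
Indeed, the polar divisor of $\zeta$ descends to the torus and is invariant under $X$, so it is empty. Then $\zeta$ is affine and $\Z^g$-periodic.

{\it Step 2: the next order.} Take $P\in L_0\cap k_1(B)$ and lift it to $\psi=P+\sum_{s>0}\psi_s\epsilon^s\in\tilde L$. We can arrange that $X\psi_s=0$ for all $s<1$. Indeed, let $s<1$ be the first index with $X\psi_s\ne0$. Applying $\epsilon\partial+X$ shows that $X\psi_s\in L_0$. In case (i) this contradicts $(*)$. In case (ii) we have $X\psi_s=X\varphi$ with $\varphi\in L_0$, and we subtract from $\psi$ the product of $\epsilon^s$ with a lift of $\varphi$. This process ends after finitely many steps.

Now apply $\partial+\epsilon^{-1}X$ to $\psi$ and put $\epsilon=0$. By Lemma \ref{drift},
\begin{equation}\label{zeta}
X\zeta+c\in L_0,\qquad\text{where}\quad\zeta=\psi_1\pm\sum_k\frac{\partial P}{\partial a_k}\frac{\partial\log\theta}{\partial w_k}.
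\end{equation}
The function $\zeta$ is $\Z^g$-periodic. Under the $k$-th column of $\tau$ it changes by $\mp2\pi i\,\partial P/\partial a_k$.

In case (i), $(*)$ gives $\partial P/\partial a_k=0$ for all $k$. Hence $L_0=k_1$.

In case (ii), let $\xi$ be a local section of $\cG$ and let $v$ be its lift to $\cF$. The bracket $[v,X]$ is vertical and lies in $\cF$, so it vanishes. Applying $v$ to (\ref{zeta}), we see that $X(v\zeta)$ is constant on the tori. By $(*)$ the quasi-periods of $v\zeta$ vanish:
$$\sum_l\xi^l\,\frac{\partial^2P}{\partial a_l\,\partial a_k}=0 .$$
Differentiate the identity $\sum_l\xi^l\,\partial P/\partial a_l=0$ with respect to $a_k$. It follows that $\partial\xi/\partial a_k$ kills every $P$, so it lies in $\cG$. Thus $\cG$ is a constant subspace in the coordinates $a$.

For a constant vector $\xi\in\cG$, the symmetry (\ref{cubic}) and the constancy of $\tau$ along $\cG$ show that $\tau\xi$ is constant. So all periods of the corresponding holomorphic differential are constant. Hence $\cG\subset H^0(K_{C_b})\subset H^1(C_b,\C)$ is invariant under monodromy. Lemma \ref{jac}(c) gives $\cG=0$, and so $\trdeg_{k_1} L_0=2g$.
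\end{proof}

\section{Algebraic relations and symmetries.}

Given finitely many Schlesinger systems on $V$, we choose one vector field $\partial$ that moves the poles of each of them.

\begin{lm}\label{cover}
Let $W$ be a product of phase spaces that contains no invariant divisor. Let $\tilde W$ be the product of $W$ with another phase space, or a Grassmann bundle of the tangent bundle of $W$. Let $Z\subset\tilde W$ be an irreducible invariant subvariety that is dominant and generically finite over $W$. Then $Z\to W$ is birational.
\end{lm}

\begin{proof}
Spread $Z$ out over a variety \'etale over $V$. By the Painlev\'e property, the local flow of $\partial$ lifts to biholomorphisms between entire fibres of $W$, and likewise of $\tilde W$. These preserve $Z$. So the closed subset of $W$ over which $Z$ fails to be finite and \'etale is invariant. It therefore has codimension at least two. Its complement is simply connected by Lemma \ref{simply}.
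\end{proof}

We need one result from the model theory of differential fields. It follows from \cite[Prop.~2.3]{MP} and the dichotomy theorem \cite{PZ}; compare \cite{Ja}.

\begin{thm}\label{model}
Let $(K,\partial)$ be an algebraically closed differential field of characteristic zero. Let $M$ be an irreducible $K$-variety of positive dimension with a derivation extending $\partial$. Assume that

(a) no power $M^r$ has a rational first integral outside $K$;

(b) every differential field between $K$ and the algebraic closure of $K(M)$ has transcendence degree $0$ or $\dim M$ over $K$.

\noindent Let $s$ be a solution that is generic over $K$. Then for every differential field $K'\supset K$ the transcendence degree of $K'(s)$ over $K'$ is $0$ or $\dim M$.
\end{thm}

In the language of those papers, (b) implies that the generic type has no proper fibration. It is then either almost internal to the constants, or interalgebraic with a power of a minimal type. Condition (a) excludes the first case, and (b) forces the power to be one.

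\begin{cor}\label{minimal}
The conclusion of Theorem \ref{model} holds for every Schlesinger system on $V$. No product of phase spaces of such systems contains an invariant divisor.
\end{cor}

\begin{proof}
Condition (a) is Proposition \ref{nodiv}. A field as in (b) defines a multivalued invariant foliation on $M$. Its graph lies in a Grassmann bundle, so it is single valued by Lemma \ref{cover}. Its rational first integrals form an invariant subfield of $K(M)$. This subfield has the same transcendence degree as the given field, since it contains the symmetric functions of the conjugates of every element. So (b) follows from Proposition \ref{nofib}.

An invariant prime divisor in a product dominates each factor, by Proposition \ref{nodiv}. Its generic point is thus a tuple of generic solutions. Adjoining them one at a time, we see that its dimension is even. The product also has even dimension, a contradiction.
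\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the solutions are dependent. Passing to a subset, we may assume that every proper subset is independent. Then $r\ge2$. Let $Z\subset M_1\times\dots\times M_r$ be the Zariski closure of $(s_1,\dots,s_r)$ over $K$. It is irreducible and invariant. Put $W=M_3\times\dots\times M_r$.

By Corollary \ref{minimal}, each $s_a$ is algebraic over the field generated by $K$ and the other solutions. So $Z$ is dominant and generically finite over both $M_1\times W$ and $M_2\times W$. By Lemma \ref{cover} it is the graph of a birational map
$$f:M_1\times W\dashrightarrow M_2\times W$$
over $W$. By the Painlev\'e property, the sets where $f$ and $f^{-1}$ fail to be local isomorphisms are invariant. So they have codimension at least two.

For general $w\in W(K)$ the map $f_w:M_1\dashrightarrow M_2$ is therefore an isomorphism in codimension one. By Theorem \ref{torelli} it is standard. There are countably many standard transformations and $K$ is uncountable, so one of them occurs for a Zariski dense set of $w$. Hence $f_w$ does not depend on $w$, and this standard transformation takes $s_1$ to $s_2$.
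\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Take a symmetry defined over $k_0$, and take $\lambda$ generic over $k_0$. The new exponents are rational first integrals. By Proposition \ref{nodiv} they depend on $\lambda$ alone. They are again generic, because the symmetry is dominant.

Let $V$ be an open subset of $\cU_N$, mapped to $\cU_N$ by the old and by the new poles. A generic solution and its image are algebraically dependent. By Theorem \ref{main} the symmetry agrees on this solution with a standard transformation. The solution, together with $u$ and $\lambda$, is a generic point over $k_0$ of the space of Fuchsian systems. So the two maps coincide.

Here $N<(N-2)m$, so there is no rank preserving middle convolution. The relabellings form the group $\mathfrak S_m\wr\mathfrak S_N$. They commute with duality, and both normalize the lattice $\Lambda/\Lambda_0\cong\Z^{N(m-1)}$. For $m=2$ duality coincides with the transposition of the eigenvalues at all poles. There are no further relations, because the group in the statement acts faithfully on $\hh$.
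\end{proof}

\appendix
\section{Appendix: Brauer classes of forms of bounded degree.}

Let $k$ be algebraically closed of characteristic $p$, and let $\mathbb L=k(t_1,\dots,t_r)$. Let $[a,b)$ be the algebra with generators $\alpha,\beta$ and relations
$$\alpha^p-\alpha=a,\qquad\beta^p=b,\qquad\alpha\beta=\beta(\alpha+1).$$
By a theorem of Kato \cite[Thm.~9.2.4]{GS}, the rule $a\,db/b\mapsto[a,b)$ defines a homomorphism $\Omega^1_{\mathbb L}\to\Br\mathbb L$, written $\eta\mapsto[\eta]$. Its kernel is generated by the exact forms and the forms $(a^p-a)\,db/b$. Thus $[\eta]=0$ means that
$$\eta=\xi-\mathsf C\xi,\qquad d\xi=0,$$
where $\mathsf C$ is the Cartier operator. Taking $\alpha=z\partial_z$ and $\beta=z$, we see that the Weyl algebra has class $[xy,x)=[y\,dx]$.

\begin{lm}\label{cartier}
Suppose that the coefficients of $\eta$ have degree at most $d$ and that $[\eta]=0$. If $p$ is large in terms of $r$ and $d$, then $d\eta=0$.
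\end{lm}

\begin{proof}
There are no non-zero regular 2-forms on $\PP^r$. So it suffices to show that $d\eta$ is regular along each component $Z=\{t=0\}$ of the polar divisor of $\eta$. Complete $t$ by $r-1$ affine coordinates to a system of \'etale coordinates at the generic point of $Z$. This identifies the completion of $\mathbb L$ with $k(Z)((t))$. Expand
$$\xi=\sum_it^i\Big(b_i\frac{dt}t+\beta_i\Big),\qquad b_i\in k(Z),\quad\beta_i\in\Omega^1_{k(Z)} .$$
Since $\xi$ is closed, the terms with $p\nmid i$ are exact and the $b_{pi}$ are $p$-th powers. Hence
$$\mathsf C\xi=\sum_it^i\Big(b_{pi}^{1/p}\,\frac{dt}t+\mathsf C\beta_{pi}\Big).$$
If the lowest index occurring in $\xi$ is negative, it also occurs in $\eta$, so it exceeds $-p$. Therefore $\mathsf C\xi$ is $\rho\,dt/t$ plus a regular form, where $\rho=b_0^{1/p}$.

The coefficient of $t^0\,dt/t$ in $\eta$ is $\rho^p-\rho$. It is obtained from $\eta$ by a bounded number of differentiations. So its poles on the normalization of $Z$ have bounded order. If $\rho$ were not constant, $\rho^p-\rho$ would have a pole of order at least $p$. Hence $\rho$ is constant, and $d\eta=-d\,\mathsf C\xi$ is regular along $Z$.
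\end{proof}

\end{document}
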